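\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\bc}{\mathbf c}
\newcommand{\M}{\mathrm M}
\newcommand{\T}{\mathbb T}
\newcommand{\B}{\mathcal B}
\newcommand{\hB}{\widehat{\mathcal B}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\err}{\mathrm{err}}
\newcommand{\mmse}{\mathrm{mmse}}

\title{On the accuracy of efficient inference from sparse observations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Liu, Mohanty and Raghavendra studied a general model of inference from sparse observations that contains stochastic block models and planted constraint satisfaction problems. They showed that an efficient algorithm beats random guessing whenever the uninformative fixed point of belief propagation is unstable.

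We study the best accuracy that can be reached efficiently. The benchmark is the error of belief propagation on the limiting tree when a vanishing fraction of the labels is revealed. We give:
\begin{enumerate}
\item[(i)] a polynomial-time algorithm that attains this error with no revealed labels, for every model without hard constraints and all but countably many densities;
\item[(ii)] a proof that, in every model, polynomials of degree $o(n)$ cannot achieve a smaller error.
\end{enumerate}
In particular, weak recovery requires degree $\Omega(n)$ when the fixed point is strictly stable.
\end{abstract}

\section{Introduction}

Color $n$ vertices at random, and then join random pairs of differently colored vertices until the average degree is $d$. Given only the graph, how well can an efficient algorithm estimate the coloring? The same question arises for the communities of a stochastic block model and for the hidden assignment of a planted constraint satisfaction problem. In each case $n$ hidden labels are seen through $\Theta(n)$ random local observations, and one can hope only for partial recovery.

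Liu, Mohanty and Raghavendra \cite{LMR} treat these problems within one model. Following the predictions of \cite{KZ,DKMZ}, they attach to it a number $\lambda_L$ that measures the growth of small perturbations of the uninformative fixed point of belief propagation (BP). When $\lambda_L>1$, their polynomial-time algorithm outputs a bounded number of vectors, one of which has some constant correlation with the hidden labels. They ask for the optimal accuracy, and for evidence that the problem is hard below the threshold. We address both questions.

\subsection{Belief Propagation with a Vanishing Hint}

Let $\M$ be a model with label set $\Sigma$ and hidden labels $\bc(1),\dots,\bc(n)$; formal definitions are in Section~\ref{sec:prelim}. Fix a function $x:\Sigma\to[-1,1]$ to be estimated, such as the indicator of a color. The neighborhood of a variable converges to a random tree. Reveal each label in this tree with probability $\eps$, and let $\err_\eps(\M)$ be the least mean squared error for estimating $x$ at the root. Our benchmark is
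\[
\err(\M)=\lim_{\eps\downarrow0}\err_\eps(\M).
\]
A model is \emph{positive} if it has no hard constraints. We write $t\M$ for the model with all observation probabilities multiplied by $t$.

\begin{theorem}[Optimal recovery]\label{thm:alg}
Let $\M$ be positive and $\kappa\in(0,1)$. There is a randomized polynomial-time algorithm that outputs $O_{\M,\kappa}(1)$ vectors in $[-1,1]^n$ such that, with probability $1-o(1)$, one of them satisfies
\[
\frac1n\sum_v\bigl(\hat x_v-x(\bc(v))\bigr)^2\le\err((1-\kappa)\M)+\kappa .
\]
\end{theorem}

As in \cite{LMR}, the output is a list because the model may have symmetries. The algorithm knows the model, and real arithmetic has unit cost.

\begin{theorem}[Low-degree lower bound]\label{thm:lower}
For every model $\M$ and $\kappa>0$ there is $\delta>0$ such that the following holds for large $n$. Condition on any assignment of types whose frequencies are within $\delta$ of their means, and on the labels of any $\delta n$ or fewer variables. If $f_1,\dots,f_n$ are polynomials of degree at most $\delta n$ in the observations, then
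\[
\E\Bigl(\frac1n\sum_v x(\bc(v))f_v\Bigr)^2\le\bigl(\E_\pi x^2-\err(\M)+\kappa\bigr)\;\E\,\frac1n\sum_vf_v^2 .
\]
In particular, $\E\,\frac1n\sum_v(f_v-x(\bc(v)))^2\ge\err(\M)-2\kappa$.
\end{theorem}

The first inequality concerns the squared overlap, and the coefficients may depend on the revealed labels. The bound is therefore not an artifact of symmetry.

The function $t\mapsto\err(t\M)$ is nonincreasing, since one can delete observations. \emph{Hence, for positive $\M$, the two theorems match for $t\M$ at all but countably many $t>0$.}

Our last result locates the point where the benchmark becomes nontrivial. A model is \emph{balanced} if the uninformative messages are a fixed point of BP, and $x$ is \emph{centered} if it has mean zero on each type.

\begin{theorem}[Stable fixed point barrier]\label{thm:ks}
Let $\M$ be balanced, possibly with hard constraints.
\begin{enumerate}
\item If $\lambda_L<1$, then $\err(\M)=\E_\pi x^2$ for every centered $x$. Thus constant correlation with the labels requires degree $\Omega(n)$.
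\item If $\lambda_L>1$, then $\err(\M)<\E_\pi x^2$ for some centered $x$, and the algorithm of Theorem~\ref{thm:alg}, run after adding slight noise, achieves weak recovery.
\end{enumerate}
\end{theorem}

The second part recovers the recovery theorem of \cite{LMR} without using their spectral bounds. The first part applies, for example, to planted $q$-coloring with $d<(q-1)^2$.

\subsection{Related Work}

\paragraph{Optimal recovery.}
For two symmetric communities, the information-theoretic optimum is reached efficiently \cite{MNS,YP}. For more communities, optimal algorithms are known when the signal is strong enough \cite{CS,GP}; the result of \cite{GP} also assumes a suitable initial estimator. Near the threshold, the algorithms for general block models and hypergraphs guarantee weak recovery \cite{AS,LMR,FSZ}. Theorem~\ref{thm:alg} needs no symmetry, signal strength or initial estimator. Its benchmark can be worse than the information-theoretic optimum, and Theorem~\ref{thm:lower} shows that low-degree polynomials face the same gap.

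\paragraph{Low-degree lower bounds.}
The framework comes from \cite{HS,SchW}. Sohn and Wein \cite{SW} rule out weak recovery below the Kesten--Stigum threshold in the block model, up to degree $n^c$ for a constant $c>0$. Kunisky \cite{Kun} rules out detection up to degree $O(n/\log n)$ in a wide class of block models. Exact low-degree errors are known in the spiked Wigner model: at constant degree \cite{MW}, at degree $o(n^{1/60})$ \cite{Li}, and, in the work of Fu, Jones, Sohn and Wein \cite{FJSW}, at degree $o(n)$ under a stability condition. The last result is the closest to Theorem~\ref{thm:lower}. It treats a dense Gaussian model through an explicit dual certificate. We know of no earlier result of this kind for bounded average degree.

\paragraph{Borrowed ideas.}
Converting polynomials into tree estimators goes back to \cite{MW}. Revealing a vanishing fraction of labels is a device used in \cite{Mon,KMS}, and held-out observations are used in \cite{HS}. Our order on channels is a Poisson form of the less-noisy order, in the $\chi^2$ formulation of \cite{MP}. The tree statements in Theorem~\ref{thm:ks} extend robust reconstruction arguments of \cite{JM,GP}. We also use reverse hypercontractivity \cite{MOS}.

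\subsection{Technical Overview}

\paragraph{The algorithm.}
We measure the information in BP messages by the determinants of finitely many quadratic forms. At each step of BP on the tree, either one of these determinants grows by a fixed factor, or the messages are already as accurate as the benchmark. This dichotomy does not require knowing the fixed points.

The algorithm guesses $O(\log n)$ labels and runs BP for a small multiple of $\log n$ steps, during which neighborhoods are trees. This multiplies the information by $n^{\Omega(1)}$. Held-out observations turn the result into independent side information, and BP is restarted. A bounded number of restarts suffices. Each restart needs to succeed only with inverse polynomial probability, because reverse hypercontractivity lets us combine such events on the same instance.

\paragraph{The lower bound.}
By induction on the degree, we simulate every polynomial estimator by an estimator on the tree, with almost the same mean and second moment for each label. Removing a variable expresses its estimator through polynomials of lower degree at its neighbors. Each such step incurs errors, which would ordinarily grow exponentially with the degree. We cancel them at every step using the event that the root's label is revealed. What remains is small as long as the degree is a small multiple of $n$.

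\subsection{Discussion and Future Work}

Our results leave three gaps. With hard constraints, the algorithm attains the benchmark of every slightly noisy version of the model, and we do not prove that these benchmarks converge to the noiseless one. At a density where the benchmark jumps, the two bounds need not meet. Finally, Theorem~\ref{thm:lower} is a statement about polynomials and not about all efficient algorithms: Gaussian elimination solves noiseless XOR equations, and our own algorithm is not presented as a polynomial. Its running time has a large exponent, and it would be interesting to make it nearly linear. We do not study detection.

\section{Preliminaries}\label{sec:prelim}

\subsection{Observation Model}

We use the model of \cite{LMR}, calling a (type, color) pair a \emph{label}.

\begin{definition}
A model has a finite label set $\Sigma$ with a prior $\pi>0$. Label $a$ has type $\tau(a)$, and type $\tau$ has probability $p_\tau$. There are finitely many factor types $i$, each with an arity $r_i\ge2$ and a nonzero \emph{density} $\phi_i:\Sigma^{r_i}\to[0,\infty)$ supported on one pattern of types.

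The labels $\bc(v)$ are drawn independently from $\pi$. Given the labels, for each $e=(i,v_1,\dots,v_{r_i})$ with distinct variables, the indicator $Y_e$ equals $1$ independently with probability $\phi_i(\bc(v_1),\dots,\bc(v_{r_i}))/n^{r_i-1}$. We observe the types and $Y$. The model is \emph{positive} if each $\phi_i$ is positive on its whole pattern.
\end{definition}

Observations of arity one can be absorbed into the types. Let $r$ be the largest arity. A \emph{slot} $\theta$ is a factor type together with a position. We write $\phi_\theta(a,\vec b)$ for the density with $a$ in that position and $\vec b$ in the others, and $\pi(\vec b)=\prod_s\pi_{b_s}$. The model is \emph{balanced} if, for each slot, $\sum_{\vec b}\phi_\theta(a,\vec b)\pi(\vec b)$ depends only on $\tau(a)$.

The null density $\bar\phi$ is the average of $\phi$ over the colors, given the types. A \emph{noisy copy} of an instance keeps each observation with probability $1-\eta$ and adds an independent instance of density $\eta\bar\phi$. We write $\mathcal N\phi=(1-\eta)\phi+\eta\bar\phi$.

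Throughout, $C$ denotes a constant independent of $n$ that may change from line to line.

\subsection{The Tree}

Put $d_a=\sum_{\theta,\vec b}\phi_\theta(a,\vec b)\pi(\vec b)$. The root $o$ has a label drawn from $\pi$. A variable with label $a$ has a list of $\mathrm{Poisson}(d_a)$ factors. Each factor independently chooses $(\theta,\vec b)$ with probability $\phi_\theta(a,\vec b)\pi(\vec b)/d_a$ and receives children with labels $\vec b$.

The observation $\T_\eps$ consists of the \emph{shape} (all types and slots), together with each label independently with probability $\eps$. With $\mmse(X\mid Z)=\E(X-\E[X\mid Z])^2$, we set $\err_\eps(\M)=\mmse(x(\bc(o))\mid\T_\eps)$.

\subsection{The Value of an Observation}

For a family $W=(W_a)_{a\in\Sigma}$ of finite measures, write $\mu\cdot W=\sum_a\mu_aW_a$ and
\[
Q^W_\mu(\xi)=\int\frac{(\xi\cdot W)^2}{\mu\cdot W}.
\]
Let $X$ be bounded and let $Z$ be an observation. Suppose a further observation $w$ has law $W_a$ given that a label $\bc$ equals $a$, and is conditionally independent of $(X,Z)$. Bayes' rule gives
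\begin{equation}\label{eq:gain}
\mmse(X\mid Z)-\mmse(X\mid Z,w)=\E\,Q^W_\mu(\xi),
\end{equation}
where $\mu_a=\Pr[\bc=a\mid Z]$ and $\xi_a=\E[(X-\E[X\mid Z])\one_{\bc=a}\mid Z]$. Note that $\sum_a\xi_a=0$ and $|\xi_a|\le2\|X\|_\infty\mu_a$.

\section{Growth of Information on the Tree}\label{sec:tree}

\subsection{Sources}

A \emph{source} is a family $\nu=(\nu_a)$ of finite measures on a space of messages, with labels of different types having mutually singular measures. On input $a$, the channel $[\nu]$ outputs $\tau(a)$ and a Poisson process of intensity $\nu_a$. We write $\oplus$ for the disjoint union of sources. The BP operator of a model is
\[
(\B\nu)_a=\sum_{\theta,\vec b}\phi_\theta(a,\vec b)\,\pi(\vec b)\;\delta_\theta\otimes\bigotimes_s[\nu]_{b_s}.
\]
The \emph{iteration} of an operator $\mathcal A$ with side information $\gamma$ is $\nu_0=\gamma$, $\nu_{t+1}=\gamma\oplus\mathcal A\nu_t$. For $\mathcal A=\B$, the channel $[\nu_t]$ is the tree of depth $t$ with an output of $[\gamma]$ at each variable.

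From now on, $\mu$ ranges over positive vectors summing to one on each type, and $\xi$ over vectors summing to zero on each type. We assume that there is such a $\xi\ne0$, as otherwise all labels are known. Write $\nu\preceq\nu'$ if $Q_\mu^\nu(\xi)\le Q_\mu^{\nu'}(\xi)$ for all $\mu,\xi$. By dominated convergence, the inequality extends to $\mu$ with zero entries when $\xi$ vanishes on those entries. The forms add under $\oplus$ and scale linearly with $\nu$. We put $\mu^0_a=\pi_a/p_{\tau(a)}$ and $Q^\nu=Q^\nu_{\mu^0}$.

\begin{lemma}\label{lem:mono}
Suppose $\nu\preceq\nu'$. Replacing an output of $[\nu]$ by an output of $[\nu']$ does not increase the $\mmse$ of a bounded $X$, in the presence of any other conditionally independent observations. Moreover $\B\nu\preceq\B\nu'$.
\end{lemma}

\begin{proof}
View $[\nu]$ as $m$ independent copies of $[\nu/m]$, and replace them one at a time. In \eqref{eq:gain}, outputs with no message or with several messages contribute $O(m^{-2})$. Hence the gain from one copy is $\E Q^\nu_\mu(\xi)/m+O(m^{-2})$. Each replacement thus loses at most $O(m^{-2})$, and we let $m\to\infty$.

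For a slot $\theta$, put $\mu'(\vec b)=\sum_a\mu_a\phi_\theta(a,\vec b)\pi(\vec b)$ and define $\xi'$ likewise. The contribution of $\theta$ to $Q_\mu^{\B\nu}(\xi)$ is
\begin{equation}\label{eq:slot}
\|\mu'\|_1\;\E\bigl(\E[X\mid\text{the outputs of }[\nu]_{b_s}\text{ for all }s]\bigr)^2,
\qquad \vec b\sim\mu'/\|\mu'\|_1,\quad X=\xi'(\vec b)/\mu'(\vec b).
\end{equation}
Apply the first claim to one child at a time.
\end{proof}

\begin{lemma}\label{lem:super}
Let $\B$ be the operator of a positive model $\M'$. Suppose that, for some $\alpha>0$, we have $Q_\mu^\nu(\xi)\ge Q^{\B\nu}_\mu(\xi)+\alpha|\xi|^2$ for all $\mu,\xi$. Then $\mmse(x(\bc(o))\mid[\nu])\le\err(\M')$.
\end{lemma}

\begin{proof}
Let $\rho_\eps$ be the source $-\log(1-\eps)\delta_a$, which reveals the label with probability $\eps$. By positivity, $|X|\le C|\xi|$ in \eqref{eq:slot}, uniformly in $\mu$. Adding $\rho_\eps$ at the children therefore raises \eqref{eq:slot} by at most $C\eps|\xi|^2$. So $\B(\rho_\eps\oplus\nu)\preceq\nu$ for small $\eps$.

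By induction, every iterate of $\B$ with side information $\rho_\eps$ is $\preceq\rho_\eps\oplus\nu$. Lemma~\ref{lem:mono} and martingale convergence give
\[
\err_\eps(\M')\ge\mmse(x(\bc(o))\mid[\rho_\eps\oplus\nu])=(1-\eps)\,\mmse(x(\bc(o))\mid[\nu]).
\]
Let $\eps\to0$.
\end{proof}

\subsection{Growing or Stalling}

Fix a positive $\M$ and $\kappa$ as in Theorem~\ref{thm:alg}. Let $\B$ be the operator of $\M'=(1-\kappa)\M$, and choose $\sigma>0$ with $(1+\sigma)^4(1-\kappa)\le1$.

The algorithm will see instances of density $\hat\phi=(1-\eta)^2\mathcal N^2\phi$. Their label frequencies $\hat\pi$ will satisfy
\begin{equation}\label{eq:typical}
|\hat\pi-\pi|^2\le\sqrt{\log n}/n .
\end{equation}
Let $\hB$ be the operator defined by $\hat\phi$ and $\hat\pi$. For a small enough constant $\eta$, all sources satisfy
\begin{equation}\label{eq:compare}
(1+\sigma)^{-3}Q_\mu^{\hB\nu}(\xi)\ge Q_\mu^{\B\nu}(\xi)-C|\hat\pi-\pi|^2|\xi|^2 .
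\end{equation}
To see this, let $\B_1$ be the operator of $\M$. The noise cancels in $\xi\cdot\hB\nu$, because $\xi$ sums to zero on each type. Positivity then gives
\[
\xi\cdot\hB\nu=(1-\eta)^4\,\xi\cdot\B_1\nu+O(|\hat\pi-\pi||\xi|)\,\mu\cdot\B_1\nu,
\qquad \mu\cdot\hB\nu\le(1+C\eta)\,\mu\cdot\B_1\nu .
\]
Hence $Q_\mu^{\hB\nu}(\xi)\ge(1+\sigma)^{-1}Q_\mu^{\B_1\nu}(\xi)-C|\hat\pi-\pi|^2|\xi|^2$ for small $\eta$, and \eqref{eq:compare} follows.

Let $\Gamma\ge2$ bound the ratio of any two positive values of any $\phi_i$. Call $\nu$ \emph{soft} if $\nu_a\le\Gamma\nu_{a'}$ whenever $\tau(a)=\tau(a')$. Every source $\hB\nu$ is soft, and soft sources satisfy
\begin{equation}\label{eq:soft}
Q_\mu^\nu\le\min\{\Gamma,\,1+\Gamma\|\mu-\mu'\|_1\}\,Q^\nu_{\mu'} .
\end{equation}
Our initial side information is the soft source
\[
(\gamma_0)_a=\frac{\log n}{n}\sum_{b:\tau(b)=\tau(a)}(1+\one_{a=b})\,\delta_b,
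\qquad\text{for which}\qquad Q_\mu^{\gamma_0}(\xi)\ge\frac{\log n}{2n}|\xi|^2 .
\]
An iteration \emph{stalls} at time $t$ if $\nu_{t+1}\preceq(1+\sigma)\nu_t$.

\begin{lemma}\label{lem:grow}
There is $c_0>0$, depending only on $\sigma,\Gamma,|\Sigma|$, with the following property. Iterate a positive multiple of $\hB$ with soft side information $\gamma$, where $Q^\gamma$ is positive definite. For each $\ell$, either the iteration stalls at some $t<\ell$, or some $\xi\ne0$ has $Q^{\nu_\ell}(\xi)\ge\Gamma^{-2}e^{c_0\ell}Q^\gamma(\xi)$.
\end{lemma}

\begin{proof}
The iterates are soft, and they increase by Lemma~\ref{lem:mono}. Fix a finite net of vectors $\mu$ whose $\ell_1$ mesh $s$ satisfies $(1+\Gamma s)^4\le1+\sigma$.

Suppose there is no stall at time $t$. By \eqref{eq:soft}, some net point $\mu$ and some $\xi$ have $Q_\mu^{\nu_{t+1}}(\xi)>\sqrt{1+\sigma}\,Q_\mu^{\nu_t}(\xi)$. The determinant of the form at this net point grows by a factor of at least $\sqrt{1+\sigma}$, and the determinants at other net points do not decrease. After $\ell$ such steps, one determinant has grown by a factor $e^{c_0|\Sigma|\ell}$. That form has therefore grown by $e^{c_0\ell}$ in some direction. Use \eqref{eq:soft} twice to pass to $\mu^0$.
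\end{proof}

Let $e_t(\gamma)=\mmse(x(\bc(o))\mid[\nu_t])$, where $\nu_t$ is the iteration of $\hB$ with side information $\gamma$ and $\bc(o)\sim\pi$. The next lemma says that a small sample of stalled messages lets BP reach the benchmark in bounded time.

\begin{lemma}\label{lem:climb}
For each $h\in(0,\sigma]$ there is a constant $t_0$ such that the following holds for large $n$. Suppose the iteration of $\hB$ with soft side information $\gamma\succeq\gamma_0$ stalls at time $t$, and put $\beta=\nu_{t+1}$. Then $e_{t_0}(h\beta)\le\err(\M')$.
\end{lemma}

\begin{proof}
Let $\nu'_s$ be the iteration of $\mathcal A=(1+\sigma)^{-2}\hB$ with side information $\gamma'=(1+\sigma)^{-2}h\beta$. We have
\[
\gamma'\oplus\mathcal A\nu_t\preceq(1+\sigma)^{-2}(1+h)\beta\preceq\nu_t .
\]
By induction, $\nu'_s\preceq\nu_t\preceq\beta=(1+\sigma)^2h^{-1}\gamma'$ for all $s$. Choose $t_0$ with $\Gamma^{-2}e^{c_0t_0}>(1+\sigma)^2/h$. By Lemma~\ref{lem:grow}, the new iteration stalls at some $s<t_0$, and so
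\[
(1+\sigma)^3\nu'_s\succeq h\beta\oplus\hB\nu'_s\succeq h\gamma_0\oplus\hB\nu'_s .
\]
By \eqref{eq:typical}, the term $h\gamma_0$ outweighs the error in \eqref{eq:compare}. Hence Lemma~\ref{lem:super} applies to $\nu'_s$. Finally, $\nu'_s$ is dominated by the iterate of $\hB$ with side information $h\beta$ at time $t_0$.
\end{proof}

\section{Optimal Recovery}\label{sec:alg}

We prove Theorem~\ref{thm:alg}. Fix labels satisfying \eqref{eq:typical}, which holds with probability $1-o(1)$. All probabilities in this section are conditional on the labels.

We work with \emph{Poisson instances}, in which each $Y_e$ is Poisson with the same mean as before and tuples with repeated variables are allowed. The true instance has density at most $C\exp(C\sum_eY_e/n)$ with respect to the Poisson one, and $\sum_eY_e=O(n)$ with high probability. So events of probability $1-o(1)$ transfer to the true instance. Random splitting divides a Poisson instance into independent ones, and a noisy copy has density $\mathcal N\phi$.

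\subsection{The Algorithm}

A \emph{detector} is a slot $\theta$, of arity $k+1$ say, with a set $S\subseteq[n]^k$. Its \emph{profile} is
\[
g(a)=n^{-k}\sum_{\vec u\in S}\hat\phi_\theta(a,\bc(\vec u)).
\]
We regard $g$ as a soft source with one possible message. It is bounded, and it belongs to an explicit set of polynomially many possibilities.

A \emph{piece} is an instance of density $h\hat\phi$, for a small constant $h$ fixed below. Take a piece that is independent of the detector. At each variable $v$, count its observations that have $v$ in slot $\theta$ and the other variables in $S$. These counts are independent and $\mathrm{Poisson}(hg(\bc(v)))$. \emph{Thus a detector and an unused piece produce exact, independent side information $[hg]$.} Detectors with the same slot and disjoint sets can share a piece.

\medskip\noindent\rule{\textwidth}{0.4pt}

\noindent\textbf{Recovery Algorithm}
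\begin{enumerate}
\item Reserve an $\eta$ fraction of the observations for steps 3 and 4.
\item Run $n^C$ independent \emph{trials} on the rest. A trial takes a noisy copy, holds out an $\eta$ fraction of it, and calls the remainder $Y^0$. It then performs a bounded number of rounds. Each round draws side information from the earlier detectors, runs BP on a new noisy copy of $Y^0$, and builds new detectors. The trial outputs its detectors, which we call a \emph{bundle}.
\item Estimate the distances between the profiles of the bundles, and keep a net of bounded size.
\item For each bundle kept, and each guess of its profile on a fixed grid, draw side information and output the estimate given by BP at depth $t_0$.
\end{enumerate}
\noindent\rule{\textwidth}{0.4pt}\medskip

Noisy copies of $Y^0$ have density $\hat\phi$. After noise is added, the reserved part and the part held out by a trial each supply $\lfloor\eta/h\rfloor$ independent pieces.

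\subsection{Two Tools}

We use the following form of reverse hypercontractivity \cite{MOS}. For each $\alpha>0$ there is $C$ such that, if $(X_k,X'_k)$ are independent pairs on finite sets with $\Pr[X'_k=y'\mid X_k=y]\ge\alpha\Pr[X'_k=y']$ for all $k,y,y'$, then
\[
\Pr[X\in A,\,X'\in B]\ge(\Pr[X\in A]\Pr[X'\in B])^C\qquad\text{for all }A,B.
\]

\begin{lemma}\label{lem:reverse}
Let $Y$ be a Poisson instance whose density $\psi$ satisfies $\psi\le\Gamma\bar\psi$, and let $Y'$ be a noisy copy. For all $[0,1]$-valued $u,v$,
\[
\E[u(Y)v(Y')]\ge\bigl(\E u(Y)\,\E v(Y')/4\bigr)^C .
\]
\end{lemma}

\begin{proof}
Approximate each Poisson coordinate by a sum of many Bernoulli coordinates. Deletions and insertions give the hypothesis above with $\alpha=\eta/(2\Gamma)$. Apply the conclusion to $\{u\ge\E u/2\}$ and $\{v\ge\E v/2\}$, which have probabilities at least $\E u/2$ and $\E v/2$, and pass to the limit.
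\end{proof}

Call a tuple of distinct variables \emph{nice at depth $t$} if their depth-$t$ neighborhoods are disjoint trees with at most $n^{0.1}$ variables in total.

\begin{lemma}\label{lem:local}
There is $c_1>0$, depending only on $\M$, with the following property. Take an instance of density $\hat\phi$ with independent side information $[\gamma]$, and let $\nu_t$ be the corresponding iteration. For $t\le c_1\log n$, distinct $u_1,\dots,u_k$ with $k\le2r$, and any set $\cS$ of tuples of observed trees,
\[
\Pr[\vec u\text{ is nice and its trees lie in }\cS]=(1+O(n^{-0.7}))\Bigl(\bigotimes_s[\nu_t]_{\bc(u_s)}\Bigr)(\cS)+O(n^{-10}).
\]
\end{lemma}

\begin{proof}
Fix a labeled forest with $m\le n^{0.1}$ variables. Its probability in the instance is given by the same product as on the tree, with two changes. First, naming its variables gives falling factorials of $n\hat\pi_b$ in place of powers. Second, in the probability that no other observation is present, a potential observation meeting the explored variables several times is counted once. Each change is a factor $1+O(m^2/n)$.

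The size of the random forest has $L^{200}$ norm at most $C^{t+1}$. For small $c_1$, it therefore exceeds $n^{0.1}$ with probability $O(n^{-10})$.
\end{proof}

\subsection{One Round}

Put $\ell=\lfloor c_1\log n\rfloor$ and $c_2=c_0c_1/4$. Given profiles $g_1,\dots,g_j$, let
\[
\gamma_j=\gamma_0\oplus hg_1\oplus\dots\oplus hg_j .
\]

\begin{lemma}\label{lem:round}
Suppose $hj\le1$ and the iteration of $\hB$ with side information $\gamma_j$ does not stall before time $\ell$. There are a profile $g_{j+1}$ and a polynomial-time procedure, specified by $O(\log n)$ bits, such that:
\begin{enumerate}
\item given an instance of density $\hat\phi$ and independent side information $[\gamma_j]$, the procedure outputs a detector with profile $g_{j+1}$ with probability at least $n^{-C}$;
\item $\det Q^{\gamma_{j+1}}\ge n^{c_2}\det Q^{\gamma_j}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\beta=\hB\nu_{\ell-1}$. By Lemma~\ref{lem:grow}, some unit vector $\xi$ has $Q^\beta(\xi)\ge n^{3c_2}Q^{\gamma_j}(\xi)$. Both forms are bounded and $Q^{\gamma_j}(\xi)\ge1/n$, so we may take $\xi$ from a grid of mesh $n^{-2}$.

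Let $z$ be the density of $\xi\cdot\beta$ with respect to $\mu^0\cdot\beta$. It is bounded by $C$ and can be computed by BP. We have $Q^\beta(\xi)=\int z^2\,d(\mu^0\cdot\beta)$, to which values $|z|\le1/n$ contribute $O(n^{-2})$. Split the integral by slot, sign and dyadic size, and change the sign of $\xi$ if needed. We find a slot $\theta$ and a power of two $s$ such that the set $\cS$ of messages with slot $\theta$ and $z>s$ satisfies
\[
s^2m\ge\frac{Q^\beta(\xi)}{C\log n}\ge n^{2c_2}Q^{\gamma_j}(\xi)\ge\frac1n,
\qquad\text{where } m=(\mu^0\cdot\beta)(\cS).
\]
In particular $s\ge n^{-1/2}/C$ and $m\ge1/(Cn)$.

The procedure takes $S$ to be the set of tuples that are nice at depth $\ell-1$ and whose trees lie in $\cS$. It is specified by $\hat\pi,g_1,\dots,g_j,\xi,\theta,s$. By Lemma~\ref{lem:local}, the profile $g$ of $(\theta,S)$ satisfies
\[
\E g(a)=(1+O(n^{-0.7}))\beta_a(\cS)+O(n^{-10}).
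\]
Hence $\E[\xi\cdot g]\ge sm/2$ and $\E[\mu^0\cdot g]\le2m$. Cauchy--Schwarz gives $\E Q^g(\xi)\ge s^2m/8$. Since $Q^g(\xi)\le C$, the event $Q^g(\xi)\ge s^2m/16$ has probability at least $1/(Cn)$.

There are polynomially many profiles, so one profile $g_{j+1}$ in this event has probability at least $n^{-C}$. Adding $hg_{j+1}$ multiplies the form by at least $n^{c_2}$ in direction $\xi$ and does not decrease it in any direction. This gives the second claim.
\end{proof}

We have $\det Q^{\gamma_0}\ge n^{-|\Sigma|}$, and $\det Q^{\gamma_j}\le C$ when $hj\le1$. So Lemma~\ref{lem:round} can be applied at most $J=\lceil(|\Sigma|+1)/c_2\rceil$ times before the iteration stalls. The number $J$ does not depend on $h$. Fix $h\le\sigma$ with
\[
\eta/h\ge3\,(J+1+\text{number of slots})^2,
\]
which provides enough pieces for everything below. Let $t_0$ be given by Lemma~\ref{lem:climb}.

\subsection{One Trial}

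Repeated use of Lemma~\ref{lem:round} defines \emph{target} profiles $g_1,\dots,g_j$, with $j\le J$, such that the iteration with $\gamma_j$ stalls at some $t<\ell$. These depend only on the labels. A trial guesses $j$, $t$, the target profiles and the procedures at random, and is right with probability at least $n^{-C}$. It runs the $j$ procedures in turn, followed by a last round described below.

The profile of a bundle is the disjoint union of the profiles of its detectors. Call a bundle \emph{good} if its profile $g$ has $e_{t_0}(hg)\le\err(\M')+\kappa/4$.

\begin{lemma}\label{lem:trial}
A trial outputs a bundle of bounded size, which is good with probability at least $n^{-C}$.
\end{lemma}

\begin{proof}
\emph{Side information.} Each round uses an unused piece for each earlier detector. To simulate $[\gamma_0]$, it draws at each variable two Poisson processes of intensity $\frac{\log n}n$ on each label of that variable's type, and takes their union. With probability at least $n^{-|\Sigma|}$, every point of the second process equals the true label of its variable. Conditioned on this event, the union has exactly the law $[\gamma_0]$.

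\emph{The last round.} Fix a small constant $\zeta$. Partition the messages of $\hB\nu_t$ into boundedly many cells, according to their slot and their likelihood vector
\[
\bigl(d(\hB\nu_t)_a\big/d(\mu^0\cdot\hB\nu_t)\bigr)_{a}\in[0,\Gamma]^\Sigma
\]
rounded to a grid of mesh $\zeta$. Each cell defines a detector, consisting of the tuples that are nice at depth $t$ and fall in that cell. Suppose the side information is independent with law $[\gamma_j]$. Lemma~\ref{lem:local}, applied to one tuple and to two, shows that each new profile has variance $o(1)$ and mean within $o(1)$ of the measure of its cell. So with probability $1-o(1)$ all new profiles are within $o(1)$ of these measures. In that case we call the last round successful.

Resampling a message within its cell according to $\mu^0\cdot\hB\nu_t$ reproduces $\hB\nu_t$ up to total variation $O(\zeta)$. The source $\gamma_0$ has mass $o(1)$. Also, changing the side information by $\zeta$ in total variation changes $e_{t_0}$ by at most $C\zeta$, as one sees by coupling the trees. Thus, if all rounds succeed, the bundle satisfies
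\[
e_{t_0}(hg)\le e_{t_0}(h\nu_{t+1})+C\zeta+o(1).
\]
It is good by Lemma~\ref{lem:climb}, provided $\zeta$ is small.

\emph{Combining the rounds.} Let $E_i$ be the event that the guesses are right and the first $i$ rounds succeed, where success in an ordinary round means producing the target profile. Condition on $E_i$, on $Y^0$, and on a correct simulation of $[\gamma_0]$ in the next round. The next side information then has exactly the law $[\gamma_i]$ and is independent of the next noisy copy $Y'$. This holds because its law depends on the earlier detectors only through their profiles.

Let $u(Y^0)=\Pr[E_i\mid Y^0]$, and let $v(Y')$ be the success probability of the next round over such side information. Then $\E v\ge n^{-C}$, and Lemma~\ref{lem:reverse} gives
\[
\Pr[E_{i+1}]\ge n^{-|\Sigma|}\,\E[u(Y^0)v(Y')]\ge n^{-|\Sigma|}\bigl(n^{-C}\Pr[E_i]\bigr)^C .
\]
The number of rounds is bounded, so the lemma follows.
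\end{proof}

\subsection{Proof of Theorem~\ref{thm:alg}}

\paragraph{Some trial succeeds.}
A trial sees its input only through one noisy copy. Let $v$ be its success probability as a function of that copy. Let $A$ be the set of inputs on which its success probability is below $n^{-C'}$. Lemmas~\ref{lem:reverse} and~\ref{lem:trial} give
\[
n^{-C'}\ge\E[\one_A\,v]\ge(n^{-C}\Pr[A])^C .
\]
So $\Pr[A]\le1/n$ for large $C'$. With high probability, $n^{C'+1}$ trials include a good bundle.

\paragraph{Pruning.}
Sort the bundles into boundedly many \emph{formats}, according to their lists of slots and cells. Consider two bundles of one format, with profiles $g,g'$. Using reserved pieces, let $Z_v$ be the difference of their count vectors at $v$. Let $Z'_v$ be the same difference computed from other reserved pieces. The terms of $\frac1n\sum_v\langle Z_v,Z'_v\rangle$ are independent and have bounded moments of every order, and the mean is
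\[
h^2\sum_a\hat\pi_a|g(a)-g'(a)|^2 .
\]
By Rosenthal's inequality and a union bound, all these means are estimated to within $o(1)$ with high probability.

Fix a small constant $\zeta'$. Keep a bundle unless its estimated squared distance to one already kept, of the same format, is at most $\zeta'^2$. The kept profiles are separated points in bounded subsets of finite-dimensional spaces, so there are $O(1)$ of them. One of them is within $C\zeta'$ of a good profile.

\paragraph{The estimates.}
Form an instance of density $\hat\phi$ from the unreserved observations. For each kept bundle, draw side information from a third set of reserved pieces. For each $\tilde g$ in a bounded grid of mesh $\zeta'$, output at every variable the depth-$t_0$ posterior mean of $x$. It is computed as if the side information were $[h\tilde g]$ and $\hat\pi=\pi$, and is set to $0$ where it is undefined. This gives $O(1)$ vectors.

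For some kept bundle and some $\tilde g$ within $C\zeta'$ of its profile, we have $e_{t_0}(h\tilde g)\le\err(\M')+\kappa/4+C\zeta'$. Couple the side information of this bundle with ideal side information $[h\tilde g]$ that is independent of the instance. We can arrange that they differ only at variables marked independently with probability $C\zeta'$.

Apply Lemma~\ref{lem:local} to one and two variables, and take a union bound over the boundedly many $\tilde g$. With high probability, the empirical error under the ideal side information is $e_{t_0}(h\tilde g)+o(1)$, and at most $C\zeta'n$ variables have a mark within depth $t_0$. The constants do not depend on $\zeta'$. For small $\zeta'$, the error is therefore at most $\err(\M')+\kappa$. \qed

\section{The Low-Degree Lower Bound}\label{sec:lower}

We prove Theorem~\ref{thm:lower}. The model may have hard constraints. Condition on the types throughout, and choose $\eps>0$ with $\err_\eps(\M)\ge\err(\M)-\kappa/2$.

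We choose further constants in the order
\[
\zeta,\quad 1/l_0,\quad \eta,\quad \alpha,\quad \delta,
\]
each small in terms of $\M$, $\kappa$, $\eps$ and the earlier ones. These are unrelated to the constants of Section~\ref{sec:alg}. We write $o_*(1)$ for a quantity that can be made arbitrarily small by the choice of $\alpha$, then $\delta$, and then $n$. A constant $C$ without a subscript depends only on $\M$.

\subsection{Setup}

Introduce independent Bernoulli$(\alpha)$ variables $s_v$ and \emph{hints} $Y_{v,b}=s_v\one[\bc(v)=b]$. Give each hint weight $1$ and each observation weight $K=rl_0$. For $N\subseteq[n]$, let $\cP_k(N)$ be the space of polynomials of weighted degree at most $k$ in the hints and observations that involve only variables in $N$.

A \emph{pinning} of $R\subseteq N$ fixes the labels in $R$. The symbols $\E$ and $\|\cdot\|$ denote expectation and $L^2$ norm conditional on the pinning. For an array $f$ indexed by $m$-tuples of distinct elements of $N\setminus R$, and $\vec b\in\Sigma^m$, define
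\[
A_{\vec b}f=\frac1{n^m\pi(\vec b)}\sum_{\vec j}\one[\bc(\vec j)=\vec b]\,f_{\vec j},
\qquad \Lambda_{\vec b}(f)=\E A_{\vec b}(f^2).
\]
By Cauchy--Schwarz,
\begin{equation}\label{eq:cs}
(A_{\vec b}f)^2\le\pi(\vec b)^{-1}A_{\vec b}(f^2).
\end{equation}
Let $\E_b$ denote expectation over a tree $T\sim\T_\eps$ with root label $b$, independent of the instance. Let $\E_{\vec b}$ do the same for several independent trees. Put $k_0=K\lfloor\delta n\rfloor$.

\begin{proposition}\label{prop:sim}
Let $0\le k\le k_0$ and $R\subseteq N\subseteq[n]$ satisfy $|R|+n-|N|\le\delta n+K(k_0-k)$. There is a linear map $U$ taking each vector $f\in\cP_k(N)^{N\setminus R}$ to a function $T\mapsto Uf(T)\in\cP_{k+1}(N)$ with finitely many values, such that for every pinning of $R$ and every label $b$,
\[
\|\E_bUf-A_bf\|^2\le\eta^2\Lambda_b(f),\qquad \E_b\|Uf\|^2\le(1+\eta)\Lambda_b(f).
\]
\end{proposition}

It is important that $U$ does not depend on $b$ or on the pinned labels.

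\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Take $N=[n]$ and $k=k_0$, and let $R$ be the set of revealed variables. Put $\Lambda=\E\frac1n\sum_vf_v^2$, so that $\sum_a\pi_a\Lambda_a(f)\le\Lambda$. The overlap $\frac1n\sum_vx(\bc(v))f_v$ is within $\sqrt{\delta\Lambda}$ in norm of $\sum_a\pi_ax(a)A_af$. This in turn is within $\eta\sqrt\Lambda$ of
\[
\sum_a\pi_ax(a)\,\E_aUf=\E_T\bigl[\E[x(\bc(o))\mid T]\;Uf(T)\bigr].
\]
By Cauchy--Schwarz, the last expression has squared norm at most $(\E_\pi x^2-\err_\eps(\M))(1+\eta)\Lambda$. This proves the first inequality.

For the second, put $q=\E_\pi x^2-\err(\M)+\kappa$. The mean squared error is at least $\E_\pi x^2-C\delta-2\sqrt{q\Lambda}+\Lambda\ge\E_\pi x^2-C\delta-q$.
\end{proof}

\subsection{Two Lemmas}

A function of independent variables is \emph{$k$-local} if it is a sum of bounded functions, each depending on at most $k$ of them.

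\begin{lemma}\label{lem:lln}
Let $X_1,X_2,\dots$ be finitely many independent variables.
\begin{enumerate}
\item Let $B_i$ be sets of variables, with each variable in at most $r$ sets. If each $G_i$ is $k$-local and has mean zero when averaged over $B_i$, then $\|\sum_iG_i\|^2\le rk\sum_i\|G_i\|^2$.
\item If $F$ is $k$-local and $y_i=y_i(X_i)$ is centered with $|y_i|\le1$, then $\|F\sum_{i\le n}y_i\|\le2\sqrt{(k+1)n}\,\|F\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Use the orthogonal (Efron--Stein) decomposition. Each component of $G_i$ is indexed by a set of at most $k$ variables that meets $B_i$. A given set meets at most $rk$ of the $B_i$. Cauchy--Schwarz within each component proves the first claim.

For the second, let $F_i$ be the average of $F$ over $X_i$. The first claim bounds $\|\sum_iy_iF_i\|$ by $\sqrt{(k+1)n}\,\|F\|$. Also $\sum_i\|F-F_i\|^2\le k\|F\|^2$, so $\sum_i\|y_i(F-F_i)\|\le\sqrt{kn}\,\|F\|$.
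\end{proof}

We generate the instance from the unpinned labels, the $s_v$, and one uniform variable for each potential observation. Every element of $\cP_k(N)$ is then $(r+1)k$-local. Fixing or averaging variables preserves locality. Note also that $k_0/n=O(K\delta)$ and $(|R|+n-|N|)/n=O(K^2\delta)$.

\begin{lemma}\label{lem:tensor}
Suppose maps as in Proposition~\ref{prop:sim} exist for $N$, for degrees $k,\dots,k+m-1$, and for each set obtained by adding fewer than $m$ variables to $R$. Then there is a linear map $U^{(m)}$, from $m$-index arrays over $\cP_k(N)$ to $\cP_{k+m}(N)$-valued functions of $m$ trees, such that for every pinning of $R$ and every $\vec b$,
\[
\|\E_{\vec b}U^{(m)}g-A_{\vec b}g\|\le C_m\eta\,\Lambda_{\vec b}(g)^{1/2},\qquad
\E_{\vec b}\|U^{(m)}g\|^2\le(1+\eta)^m\Lambda_{\vec b}(g).
\]
\end{lemma}

\begin{proof}
We induct on $m$. Write $\vec b=(b_1,\vec b')$. For each $\vec j'=(j_2,\dots,j_m)$, apply the map for $R\cup\vec j'$ to the first index of $g$. This gives an array $g'(T_1)$ with $m-1$ indices. Set $U^{(m)}g=U^{(m-1)}g'(T_1)$.

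Use the guarantees of the first map with $\vec j'$ pinned to $\vec b'$, and sum over $\vec j'$ with weights proportional to $\Pr[\bc(\vec j')=\vec b']$. This gives
\[
\E_{b_1}\Lambda_{\vec b'}(g')\le(1+\eta)\Lambda_{\vec b}(g),\qquad
\Lambda_{\vec b'}(\E_{b_1}g'-A_{b_1}g)\le\eta^2\Lambda_{\vec b}(g),
\]
where $A_{b_1}$ acts on the first index. The first bound and the induction hypothesis give the second moment estimate.

By linearity, $\E_{\vec b}U^{(m)}g=\E_{\vec b'}U^{(m-1)}(\E_{b_1}g')$. By the induction hypothesis and Jensen's inequality, this is within $2C_{m-1}\eta\Lambda_{\vec b}(g)^{1/2}$ of $A_{\vec b'}\E_{b_1}g'$. The second bound and \eqref{eq:cs} compare the latter with $A_{\vec b'}A_{b_1}g=A_{\vec b}g$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:sim}}

We induct on $k$. When $k<K$, the function $g$ below is zero on regular configurations and the induction hypothesis is not used.

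\paragraph{Step 1: removing one variable.}
Fix $i\in N\setminus R$, and condition on $\bc(i)=a$. The \emph{configuration} $\omega$ at $i$ consists of $s_i$ and a randomly ordered list of the observations inside $N$ that contain $i$. Write $\emptyset$ for the empty list with $s_i=0$. Substituting $\omega$ into $f_i$ gives $f_i(\omega)\in\cP_k(N\setminus i)$.

Let $\cF$ be generated by the other labels and by the hints and observations not involving $i$. Define
\[
\bar f_i=\E[f_i\mid\cF,\bc(i)=a],\qquad V_i=\|f_i-\bar f_i\|^2,\qquad u=f_i(\emptyset)-\bar f_i,\qquad g=f_i(\omega)-f_i(\emptyset).
\]
Since $\Pr[\omega=\emptyset\mid\cF]\ge1/C$, we have $\|u\|^2\le CV_i$. Since $g=(f_i-\bar f_i)-u$,
\begin{equation}\label{eq:g}
\E[g\mid\cF]=-u,\qquad\|g\|^2=V_i+\|u\|^2\le CV_i .
\end{equation}

Call $\omega$ \emph{regular} if $s_i=0$, it has at most $l_0$ observations, and their other variables are distinct and outside $R$. Uniformly in the labels, $\omega$ is irregular with probability at most $\zeta^2/16$. A regular $\omega$ is a list $\vec\theta$ of slots together with a tuple $\vec j$ of $m<K$ variables. For each $\vec\theta$, the values of $g$ form an array $g_{\vec\theta}$ with entries in $\cP_{k-K}(N\setminus i)$. Indeed, only monomials containing an observation at $i$ survive the subtraction.

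Let $w(\vec\theta,\vec b)$ be the probability that a root with label $a$ has slot list $\vec\theta$ and children with labels $\vec b$. For a list of length $l$, it equals $\frac{e^{-d_a}}{l!}\prod_s\phi_{\theta_s}(a,\vec b_s)\pi(\vec b_s)$. Let $n_b$ count the variables of $N\setminus i$ with label $b$, and put $\Delta=\alpha+1/n+\sum_b|n_b/n-\pi_b|$. The expected number of observations at $i$, given $\cF$, is $d_a+O(\Delta)$. So for regular configurations,
\[
\Pr[\omega=(\vec\theta,\vec j)\mid\cF]=(1+O_{l_0}(\Delta))\,\frac{w(\vec\theta,\bc(\vec j))}{n^m\,\pi(\bc(\vec j))}.
\]
By Lemma~\ref{lem:lln}(2), $\|\Delta F\|\le o_*(1)\|F\|$ for every $F\in\cP_k(N\setminus i)$ and every pinning of $R\cup\vec j$. Applying this to each entry of $g_{\vec\theta}$ shows that
\[
\E[\Delta^pA_{\vec b}(g_{\vec\theta}^2)]\le o_*(1)\Lambda_{\vec b}(g_{\vec\theta})\qquad(p=1,2).
\]
Now expand $\|g\|^2$ and $\E[g\mid\cF]$ over configurations. With sums over lists of length at most $l_0$, we obtain
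\begin{equation}\label{eq:cavity}
\sum_{\vec\theta,\vec b}w\,\Lambda_{\vec b}(g_{\vec\theta})\le(1+o_*(1))\|g\|^2,\qquad
\Bigl\|u+\sum_{\vec\theta,\vec b}w\,A_{\vec b}g_{\vec\theta}\Bigr\|\le(\zeta/4+o_*(1))\|g\| .
\end{equation}
In the second bound, we used \eqref{eq:cs} for the $O_{l_0}(\Delta)$ terms and Cauchy--Schwarz for the irregular configurations.

\paragraph{Step 2: passing to the tree.}
Suppose the root of $T$ has a slot list $\vec\theta$ of length between $1$ and $l_0$, with subtrees $T_1,\dots,T_m$. Set
\[
G_i(T)=U^{(m)}g_{\vec\theta}(T_1,\dots,T_m),
\]
using Lemma~\ref{lem:tensor} on $N\setminus i$. Otherwise set $G_i(T)=0$. The lemma is available by induction: the degrees it needs are below $k$, and $|R|+n-|N|$ rises by at most $K$.

Put $F_i(T)=f_i(\emptyset)+G_i(T)$. Since $m<K$, this lies in $\cP_k(N\setminus i)$. Its definition does not involve $a$, the pinned labels, or whether the root is revealed.

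Because $\eta$ is small in terms of $l_0$ and $\zeta$, Lemma~\ref{lem:tensor} and \eqref{eq:cavity} give
\[
\E_a\|G_i\|^2\le(1+\zeta)\|g\|^2,\qquad\|u+\E_aG_i\|\le\zeta\|g\| .
\]
We have $F_i-\bar f_i=u+G_i$. By \eqref{eq:g},
\begin{align}
\|\E_aF_i-\bar f_i\|^2&\le C\zeta^2V_i,\label{eq:bias}\\
\E_a\|F_i-\bar f_i\|^2&\le-\|u\|^2+2\zeta\|u\|\|g\|+(1+\zeta)\|g\|^2\le(1+C\zeta)V_i.\label{eq:var}
\end{align}
Both $F_i(T)$ and $\bar f_i$ are $\cF$-measurable, and $\cF$ is independent of $\bc(i)$. So we may drop the conditioning on $\bc(i)=a$ from the left sides.

\paragraph{Step 3: averaging.}
Let $\tau=\tau(a)$, which is visible in $T$. Define $F(T)$, $\bar f$, $V$ and $S$ by summing $F_i(T)$, $\bar f_i$, $V_i$ and $\|\bar f_i\|^2$, respectively, over the $i\in N\setminus R$ of type $\tau$, with weight $1/(np_\tau)$. Then $\Lambda_a(f)=S+V$. The weights sum to at most $1+C\delta$, so \eqref{eq:bias} and \eqref{eq:var} give
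\begin{equation}\label{eq:avg}
\|\bar f\|^2\le(1+C\delta)S,\qquad\|\E_aF-\bar f\|^2\le C\zeta^2V,\qquad\E_a\|F-\bar f\|^2\le(1+C\zeta)V .
\end{equation}

We next compare $\bar f$ with $A_af$. We have
\[
A_af-\bar f=\frac1{n\pi_a}\sum_i\bigl(\one[\bc(i)=a]f_i-\Pr[\bc(i)=a]\,\bar f_i\bigr).
\]
The $i$th term has mean zero when averaged over $\bc(i)$, $s_i$ and the uniform variables of the observations containing $i$. Its squared norm is at most $\E[\one_{\bc(i)=a}f_i^2]$. Lemma~\ref{lem:lln}(1) gives $\|A_af-\bar f\|^2\le O(K\delta)\Lambda_a(f)$.

The average $A_af$ involves hidden labels, but the hints let us approximate it by a polynomial. Let $f_i^a$ be $\alpha$ times $f_i$ with $i$ hinted as $a$, plus $1-\alpha$ times $f_i$ with $i$ not hinted. Put
\[
\tilde A_af=\frac1{n\pi_a\alpha}\sum_iY_{i,a}f_i^a\ \in\cP_{k+1}(N).
\]
The difference $\tilde A_af-A_af$ is $1/(n\pi_a)$ times the sum of the terms $\one[\bc(i)=a](s_if_i^a/\alpha-f_i)$. The $i$th term has mean zero over $s_i$, and squared norm at most $(4/\alpha)\E[\one_{\bc(i)=a}f_i^2]$. Lemma~\ref{lem:lln}(1) applies again. Since $\delta$ is small in terms of $\alpha$,
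\begin{equation}\label{eq:proxy}
\|\tilde A_af-A_af\|^2+\|\tilde A_af-\bar f\|^2\le o_*(1)\Lambda_a(f).
\end{equation}

\paragraph{Step 4: cancelling the errors.}
Define
\[
Uf(T)=\begin{cases}F(T)&\text{if the root's label is not revealed,}\\
\E_aF+\eps^{-1}(\tilde A_af-\E_aF)&\text{if it is revealed to be }a.\end{cases}
\]
This is linear in $f$, takes values in $\cP_{k+1}(N)$, and does not depend on the pinned labels. We have $\E_aUf=\tilde A_af$ exactly, so \eqref{eq:proxy} gives the first claim of the proposition.

Bound the variance of $Uf$ by its mean squared distance from $\E_aF$. Then \eqref{eq:avg} and \eqref{eq:proxy} give
\begin{align*}
\E_a\|Uf\|^2&\le\|\tilde A_af\|^2+(1-\eps)\,\E_a\|F-\E_aF\|^2+\eps^{-1}\|\tilde A_af-\E_aF\|^2\\
&\le S+\bigl[(1-\eps)(1+C\zeta)+C\zeta^2/\eps\bigr]V+o_*(1)\Lambda_a(f).
\end{align*}
The bracket is at most $1$ when $\zeta$ is small in terms of $\eps$. Since $S+V=\Lambda_a(f)$, the total is at most $(1+\eta)\Lambda_a(f)$. None of the constants depends on $k$, so the induction closes. \qed

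\section{The Stable Fixed Point Barrier}

We prove Theorem~\ref{thm:ks}. In a balanced model, the shape of the tree is independent of the root's label given its type. Given the shape, each label has the law $\pi$ conditioned on its type.

Let $\mathcal H\subseteq L^2(\pi)$ be the space of centered functions. For a variable $u$ of the tree, put $P_ux(b)=\E[x(\bc(o))\mid\text{shape},\bc(u)=b]$, extended by zero outside the type $\tau_u$ of $u$. Define an operator on quadratic forms on $\mathcal H$ by
\[
(LQ)(x)=\E\sum_{u\text{ at depth }1}p_{\tau_u}^{-1}\,Q(P_ux).
\]
By the Markov property, with $x$ ranging over an orthonormal basis of $\mathcal H$,
\[
\alpha_\ell:=\sum_x(L^\ell\|\cdot\|^2)(x)=\E\sum_{u\text{ at depth }\ell}\ \sum_x(P_ux)(\bc(u))^2 .
\]
Up to constant factors this is the amplification factor of \cite{LMR}, and $\lambda_L=\lim_\ell\alpha_\ell^{1/\ell}$.

\paragraph{The stable case.}
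Let $W$ be the channel given by $\T_\eps$ up to depth $t$, and let $I_t=\sum_x\E(\E[x(\bc(o))\mid W])^2$, summed over the same basis. This is the $\chi^2$-information given the type. For labels $a,b$ of one type, comparing Hellinger distances to the average law gives
\[
\int\frac{(W_a-W_b)^2}{W_a+W_b}\le CI_t .
\]

Let $\mu$ be any prior on one type, and let $\xi=\mu y$ with $\E_\mu y=0$. Then $\xi\cdot W=\frac12\sum_{a,b}\mu_a\mu_b(y_a-y_b)(W_a-W_b)$. For $a\ne b$ we also have $\mu_a\mu_b(W_a+W_b)\le\mu\cdot W$. Cauchy--Schwarz therefore gives $Q_\mu^W(\xi)\le CI_t\,\E_\mu y^2$. If $\rho=CI_t\le1$, the right side is the form of the channel that reveals the label with probability $\rho$.

By \eqref{eq:gain}, we can replace the subtrees below depth $\ell$ by that channel, one at a time, without decreasing $I_{t+\ell}$. In the resulting tree, the event that nothing is revealed contributes zero. The event that exactly one label is revealed, at depth $\ell$, contributes at most $\rho\alpha_\ell$. The remaining events have probability at most $C_\ell(\eps+\rho^2)$. Thus
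\[
I_{t+\ell}\le C\alpha_\ell I_t+C_\ell(\eps+I_t^2).
\]
If $\lambda_L<1$, fix $\ell$ with $C\alpha_\ell\le1/2$. Since $I_0=O(\eps)$, induction gives $\sup_tI_t=O(\eps)$ for small $\eps$. Hence $\err(\M)=\E_\pi x^2$ for centered $x$, and Theorem~\ref{thm:lower} gives the claim about polynomials.

\paragraph{The unstable case.}
The form $Q(x)=\E(\E[x(\bc(o))\mid\T_\eps])^2$ is positive definite on $\mathcal H$. For each child $u$ of the root, let $f_u$ be the posterior mean of $(P_ux)(\bc(u))$ computed from the subtree of $u$ alone. Put $f=\sum_uf_u$. Then
\[
\E[x(\bc(o))f]=\E\sum_uf_u^2=(LQ)(x).
\]
Condition on the shape up to depth one. Different $f_u$ are independent given the children's labels. Moreover $\E(\E[f_u\mid\bc(u)])^2\le\|Q\|\,\E f_u^2$, because $\E[f_u\mid\bc(u)]$ is the image of $P_ux$ under the operator representing $Q$. The slot counts are Poisson, so the cross terms in $\E f^2$ total at most $C\|Q\|(LQ)(x)$. Therefore
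\[
Q(x)\ge\frac{(\E[x(\bc(o))f])^2}{\E f^2}\ge\frac{(LQ)(x)}{1+C\|Q\|}.
\]
Iterating gives $\lambda_L\le1+C\|Q\|$. This holds for all $\eps$, so the limit of $Q$ as $\eps\to0$ has norm at least $(\lambda_L-1)/C$. If $\lambda_L>1$, then $\err(\M)<\E_\pi x^2$ for some centered $x$.

Finally, the model with density $\mathcal N\phi$ is positive and balanced, and a noisy copy of a Poisson instance has this density. Adding noise multiplies $\lambda_L$ by $(1-\eta)^2$, and scaling the density by $1-\kappa$ multiplies it by $1-\kappa$. For small $\eta$ and $\kappa$, Theorem~\ref{thm:alg} thus outputs a vector in $[-1,1]^n$ whose error is below $\E_\pi x^2$ by a positive constant. Expanding the square shows that its inner product with $(x(\bc(v)))_v$ is $\Omega(n)$. \qed

\end{document}
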